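\documentclass[reqno,a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\title{Gaussian heat kernel bounds and the distance function\\ at singular times of the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\providecommand{\abs}[1]{\lvert #1\rvert}
\providecommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Rc}{\mathrm{Rc}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lap}{\triangle}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{mainthm}[lemma]{Main Theorem}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

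\begin{document}
\maketitle

\begin{abstract}
We consider closed Ricci flows of any dimension whose scalar curvature blows up at most at the Type~I rate. We prove that the heat kernel satisfies two-sided Gaussian bounds in terms of the current distance function, uniformly up to the singular time. Moreover, the diameter stays bounded and the time slices converge in the Gromov--Hausdorff sense to a compact geodesic space. In particular, the bounded diameter conjecture holds for Type~I flows in all dimensions. Nothing is assumed about the Ricci or sectional curvature. In fact, all conclusions follow from an on-diagonal lower bound for the heat kernel, which is also necessary for the Gaussian bounds.
\end{abstract}

\section{Introduction and Main Results}

By the work of Li and Yau \cite{LY}, the heat kernel of a complete manifold with nonnegative Ricci curvature and Euclidean volume growth lies between two Gaussians. We ask how much of this survives when the metric evolves and runs into a singularity.

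Throughout, $(M^n,g(t))$ is a solution of $\partial_tg=-2\Rc$ on a closed connected manifold, defined on $[0,T)$ with $T<\infty$. We write $d_t$ for the distance function of $g(t)$ and $H(x,t;y,s)$ for the fundamental solution of $\Box:=\partial_t-\Lap_{g(t)}$. The estimate in question is
\begin{equation}\label{eq.gauss}
\frac{1}{C(t-s)^{n/2}}\,e^{-\frac{Cd_t^2(x,y)}{t-s}}\leq H(x,t;y,s)\leq\frac{C}{(t-s)^{n/2}}\,e^{-\frac{d_t^2(x,y)}{C(t-s)}},
\end{equation}
with one constant for all $0\leq s<t<T$.

The upper bound was proved by Chau--Tam--Yu \cite{CTY} for bounded curvature and by Cao--Zhang \cite{CZ} for nonnegative Ricci curvature. Buzano and Yudowitz \cite{BY} replaced these assumptions by bounds on the growth of the distance function. Bamler and Zhang \cite{BZ} obtained two-sided bounds and distance distortion estimates when the scalar curvature $R$ is bounded. Without any assumption, the following is known.

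\begin{thm}[cf.~Bamler {\cite[Theorem 7.2]{Bam1}}]\label{thm.bamler}
There is a constant $C$, depending on $n$, $T$ and $g(0)$, such that for all $x\in M$ and $0\leq s<t<T$ one can find $z\in M$ with
\[
H(x,t;y,s)\leq\frac{C}{(t-s)^{n/2}}\,e^{-\frac{d_s^2(z,y)}{9(t-s)}}\qquad\text{for all }y\in M.
\]
\end{thm}

Under a Type~I bound one may take $z=x$; see also Mantegazza--M\"uller \cite{MM} and Hallgren \cite{Hal}. However, the distance is then measured at the \emph{earlier} time $s$. Passing to $d_t$ requires control on how much distances can expand near a singularity, and a Type~I bound by itself only gives a factor that is a power of $(T-s)/(T-t)$.

This is a substantial issue. By the maximum principle, $H(\cdot,t;\cdot,0)$ has a positive lower bound for $t\geq T/2$. So the upper bound in \eqref{eq.gauss} forces the diameter to stay bounded as $t\nearrow T$. That this always happens is the \emph{bounded diameter conjecture}, usually attributed to Perelman.

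Topping \cite{Top} and Zhang \cite{Z14} estimated the diameter in terms of $\int\abs{R}^{(n-1)/2}$. In dimension three, the conjecture was proved by Gianniotis \cite{Gi2} for Type~I flows and by Fang--Li \cite{FL2} in general, and Gromov--Hausdorff convergence of time slices was established by Li \cite{Li}. For diameter bounds, Gaussian bounds and Gromov--Hausdorff limits along the K\"ahler--Ricci flow, see \cite{ST,GPSS,LZ,ZZ}. To our knowledge, in dimension $n\geq4$ neither the diameter bound nor the existence of a Gromov--Hausdorff limit was known for general flows with $\abs{\Rm}\leq C/(T-t)$.

We prove all of these statements under the \emph{on-diagonal lower bound}
\begin{equation}\label{eq.L}
H(x,t;x,s)\geq\frac{a}{(t-s)^{n/2}}\qquad\text{for all }x\in M,\ 0\leq s<t<T.
\end{equation}

\begin{mainthm}[Distance distortion and Gaussian bounds]\label{thm.main}
Suppose that \eqref{eq.L} holds for some $a>0$. Then there is a constant $C$, depending on $n$, $T$, $g(0)$ and $a$, such that
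\begin{equation}\label{eq.distortion}
d_s(x,y)-C\sqrt{t-s}\leq d_t(x,y)\leq C\big(d_s(x,y)+\sqrt{t-s}\big)
\end{equation}
for all $x,y\in M$ and $0\leq s<t<T$, and such that \eqref{eq.gauss} holds. In particular, \eqref{eq.gauss} and \eqref{eq.L} are equivalent.
\end{mainthm}

\begin{cor}[Flows with Type I scalar curvature]\label{cor.main}
Suppose that $R\leq C_0/(T-t)$ on $M\times[0,T)$, or more generally that \eqref{eq.L} holds.
\begin{itemize}
\item[i)] The estimates \eqref{eq.gauss} and \eqref{eq.distortion} hold, and $\sup_{t<T}\operatorname{diam}(M,g(t))<\infty$.
\item[ii)] As $t\nearrow T$, the functions $d_t$ converge uniformly on $M\times M$ to a pseudometric $d_T$, and \eqref{eq.distortion} remains true for $t=T$.
\item[iii)] The manifolds $(M,g(t))$ converge in the Gromov--Hausdorff sense to the compact geodesic space $M/\{d_T=0\}$.
\end{itemize}
\end{cor}

The hypothesis allows Type~II blow-up of the full curvature tensor, so we have no bounded geometry at any scale. It does not cover every flow. By Lemma \ref{lem.basic}\,iii), it excludes Type~II singularities modelled on the Bryant soliton, and for such flows our argument says nothing about the diameter.

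Let us describe the proof. Conjugate heat kernels define a coarse metric $\rho$ on a time slice, and we have to join any two points by a curve of length at most $C\rho$. We argue by induction on a lower bound for the pointed Nash entropy. If the entropy is not almost constant near a point, approximate dilations allow us to pass through a region of higher entropy. If it is almost constant, then $\rho$ is approximately bi-Lipschitz to some $\RR^k$, through coordinates that solve the heat equation. These coordinates might degenerate slowly over many scales. The main estimate shows that the degeneration is controlled \emph{linearly} by the entropy drop, and hence occurs only on a set of small measure. A random segment in $\RR^k$ then gives the desired curve.

Several ideas are borrowed. The use of differences of heat kernel potentials as splitting functions is due to Bamler \cite{Bam2}, and distances similar to $\rho$ appear in \cite{Bam1,FL1}. Hessian estimates that are linear in an entropy drop were introduced by Cheeger--Jiang--Naber \cite{CJN}, and by Gianniotis \cite{Gi1} for flows with Type~I curvature tensor. The stopping time argument is in the spirit of David--Semmes \cite{DS}. We do not use any structure theory for singular limits of Ricci flows.

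Section \ref{sec.prelim} collects estimates at comparable times and introduces $\rho$. Sections \ref{sec.dilation} and \ref{sec.flat} treat the two cases described above, and Section \ref{sec.proof} combines them.

\section{Estimates at comparable times}\label{sec.prelim}

From now on we assume \eqref{eq.L}. Constants $c,C>0$ depend only on $n$, $T$, $g(0)$ and $a$, and subscripts such as in $C_A$ indicate further dependence. After recalling known results, we reduce Theorem \ref{thm.main} to a statement about a single time slice and prove three local estimates.

\subsection{Known Results}

A function $v$ is \emph{caloric} if $\Box v=0$. For $\tau=t-s$, consider the probability measure
\[
d\nu_{x,t;s}=H(x,t;\cdot,s)\,dV_{g(s)}=(4\pi\tau)^{-n/2}e^{-f}dV_{g(s)}.
\]
We will constantly use the identities
\begin{equation}\label{eq.bochner}
\frac{d}{ds}\int\phi\,d\nu_{x,t;s}=\int\Box\phi\,d\nu_{x,t;s},\qquad
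\Box\abs{\nabla v}^2=-2\abs{\nabla^2v}^2+2\langle\nabla v,\nabla\Box v\rangle.
\end{equation}
If $v$ is caloric, then $\abs{\nabla v}$ is a weak subsolution. If $v$ is defined on all of $M$, its Lipschitz constant is non-increasing and $\abs{\nabla v}(\cdot,t)\leq\tau^{-1/2}\sup\abs{v(\cdot,s)}$. By duality, the $W_1$-Wasserstein distance between two conjugate heat kernel measures is non-decreasing in $s$. Also, $R\geq-C$.

Set
\[
E=\Rc+\nabla^2f-\tfrac{1}{2\tau}g,\qquad w=\tau(2\Lap f-\abs{\nabla f}^2+R)+f-n.
\]
The conjugate heat equation for $H$ and the definition of $E$ give
\begin{equation}\label{eq.w}
\Box(\tau f)=-w-\tfrac n2,\qquad w=2\tau\tr E-\tau R-\tau\abs{\nabla f}^2+f.
\end{equation}
Besides Theorem \ref{thm.bamler}, we use the following facts.

\begin{itemize}
\item[(K1)] (Perelman \cite{P}, see also \cite{HN}.) We have $w\leq0$ and $(-\partial_s-\Lap+R)(wH)=-2\tau\abs{E}^2H$. The function $\WW(\tau)=\int w\,d\nu$ is non-increasing, tends to $0$ as $\tau\to0$, and is at least $-C$. The Nash entropy $\int f\,d\nu-\frac n2$ equals $\frac1\tau\int_0^\tau\WW$.
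\item[(K2)] (Hein--Naber \cite{HN}.) If $\int\phi\,d\nu=0$, then $\int\phi^2d\nu\leq2\tau\int\abs{\nabla\phi}^2d\nu$.
\item[(K3)] (Bamler \cite[Theorems 5.9 and 8.1]{Bam1}.) For fixed $s$, the Nash entropy as a function $\NN^*$ of $(x,t)$ satisfies $\abs{\nabla\NN^*}\leq C\tau^{-1/2}$ and $-\frac{n}{2\tau}\leq\Box\NN^*\leq0$. All geodesic balls satisfy $\Vol_{g(t)}B_t(x,r)\leq Cr^n$.
\item[(K4)] (Zhang \cite[Theorem 3.3]{Z06}.) If $0<v\leq J$ is caloric on $M\times[s,t]$, then $\abs{\nabla\log v}^2\leq\tau^{-1}\log(J/v)$ at time $t$.
\end{itemize}

Integration by parts gives
\[
\int w\phi^2d\nu=\int\Big((\tau\abs{\nabla f}^2+\tau R+f-n)\phi^2-4\tau\phi\langle\nabla\phi,\nabla f\rangle\Big)d\nu.
\]
Since $w\leq0$, $f\geq-C$ and $\tau R\geq-C$, we obtain the Hardy type inequality
\begin{equation}\label{eq.hardy}
\int\big(\abs{w}+\tfrac\tau2\abs{\nabla f}^2\big)\phi^2d\nu\leq\int\big(C\phi^2+8\tau\abs{\nabla\phi}^2\big)d\nu.
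\end{equation}

\subsection{A Coarse Metric on a Time Slice}

The arguments in the next lemma are essentially those of \cite{BZ}.

\begin{lemma}[Consequences of the on-diagonal bound]\label{lem.basic}
Let $0\leq s<t<T$ and $\tau=t-s$.
\begin{itemize}
\item[i)] $c\tau^{-n/2}e^{-Cd_s^2(x,y)/\tau}\leq H(x,t;y,s)\leq C\tau^{-n/2}e^{-cd_s^2(x,y)/\tau}$.
\item[ii)] $d_s\leq d_t+C\sqrt\tau$.
\item[iii)] $\Vol_{g(s)}B_s(x,r)\geq cr^n$ if $r^2\leq T-s$.
\item[iv)] $d_t\leq C_A(d_s+\sqrt\tau)$ if $A\geq1$ and $\tau\leq A(T-t)$.
\end{itemize}
\end{lemma}

\begin{proof}
Taking $y=x$ in Theorem \ref{thm.bamler} and using \eqref{eq.L} gives $d_s(z,x)\leq C\sqrt\tau$, and hence the upper bound in i). With (K3), it follows that
\begin{equation}\label{eq.moment}
\int e^{d_s(x,\cdot)/\sqrt\tau}\,d\nu_{x,t;s}\leq C.
\end{equation}
Together with the monotonicity of $W_1$, this proves ii). For small $c$, the measure $\nu_{x,s+cr^2;s}$ gives mass at least $\frac12$ to $B_s(x,r)$ and has density at most $Cr^{-n}$. This proves iii).

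For iv), it suffices to bound the $d_t$-diameter of $B=B_s(x,\sqrt\tau)$. By ii), the balls $B_t(y,\sqrt{\tau/A})$ with $y\in B$ lie in $B_s(x,C\sqrt\tau)$. This set has $g(t)$-volume at most $C\tau^{n/2}$ because $R\geq-C$. By iii), at most $C_A$ of these balls can be disjoint. Since $B$ is connected, iv) follows.

Finally, let $m=(s+t)/2$. By \eqref{eq.L} and (K4) on $[s+\tau/4,m]$,
\[
H(z,m;y,s)\geq c\tau^{-n/2}e^{-Cd_m^2(z,y)/\tau}.
\]
Integrate against $\nu_{x,t;m}$, and use \eqref{eq.moment} and iv) on $[s,m]$. This gives the lower bound in i).
\end{proof}

Fix $t_0\in[T/2,T)$. \emph{Until the last subsection, we translate time so that $t_0$ becomes $0$.} No constant will depend on $t_0$. We write $\nu_{p;t}$ (or $\nu_p$), $f_p$, $E_p$ and $w_p$ for the objects based at $(p,0)$, and $\tau=-t$. Define
\[
\rho(x,y):=\inf_{0\leq r\leq\sqrt{t_0}}\Big(r+W_1^{g(-r^2)}(\nu_{x;-r^2},\nu_{y;-r^2})\Big).
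\]
The triangle inequality follows from the monotonicity of $W_1$. By \eqref{eq.moment}, the Wasserstein term differs from $d_{-r^2}(x,y)$ by at most $Cr$. Lemma \ref{lem.basic} therefore gives, for $0<r\leq\sqrt{t_0}$,
\begin{equation}\label{eq.rho}
\rho\leq d_{-r^2}+Cr,\qquad\quad\rho(x,y)\leq Ar\ \Longrightarrow\ d_{-r^2}(x,y)\leq C_Ar.
\end{equation}
It also gives $\rho\leq d_0\leq C_{t_0}\rho$. Our task is to remove the dependence on $t_0$.

\begin{thm}[Comparison with the coarse metric]\label{thm.rho}
We have $d_0\leq C\rho$.
\end{thm}

From now on, $B(x,r)$ denotes the closed $\rho$-ball. By \eqref{eq.rho} and the volume bounds, $\rho$ is uniformly doubling. By \eqref{eq.rho} again, $B(x,r)$ lies in a connected subset of $B(x,Cr)$, namely a geodesic ball of $g(-r^2)$. From \eqref{eq.moment} we get
\begin{equation}\label{eq.tail}
\int e^{\rho(p,\cdot)/r}\,d\nu_{p,t;s}\leq C\qquad\text{for }-r^2\leq s<t\leq0.
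\end{equation}
If $v$ is caloric on $M\times[-r^2,0]$ with $\abs{\nabla v}\leq m$, and $\rho(x,y)<r$, then
\begin{equation}\label{eq.lip}
\abs{v(x,t)-v(x,0)}\leq Cm\sqrt{\abs t},\qquad\abs{v(x,0)-v(y,0)}\leq m\rho(x,y).
\end{equation}

Let $\NN_{x,t}(r)$ be the Nash entropy of $\nu_{x,t;-r^2}$, and put $\NN_x(r)=\NN_{x,0}(r)$. The function $\NN_x$ is non-increasing, with values in $[-C,0]$. For $0\leq\sigma\leq r/2$,
\begin{equation}\label{eq.Nlip}
\abs{\NN_{y,-\sigma^2}(r)-\NN_x(r)}\leq C(\sigma+\rho(x,y))/r.
\end{equation}
Indeed, we may assume $\ell:=\sigma+\rho(x,y)\leq r/2$. Then (K3), \eqref{eq.bochner} and \eqref{eq.moment} show that both terms are within $C\ell/r$ of $\NN_{x,-\ell^2}(r)$.

All of these estimates are invariant under parabolic rescaling, so we often normalise the scale under consideration to be $1$. Caloric functions are rescaled like lengths. It is understood that all scales occurring in a hypothesis are at most $\sqrt{t_0}$.

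\subsection{Local Estimates for Caloric Functions}

For $A\geq2$, set
\[
Q_A(x,r):=B(x,Ar)\times[-A^2r^2,-A^{-2}r^2].
\]
Let $\norm{\cdot}_A$ be the space-time $L^2$-norm on $Q_A=Q_A(x,r)$, computed after rescaling to $r=1$. The volume of $Q_A(x,1)$ lies in $[c,C_A]$. For $p\in B(x,A)$, we have $C_A^{-1}\leq H(p,0;\cdot,\cdot)\leq C_A$ on this cylinder.

Let $\psi$ be the caloric function on $M\times[-r^2,0]$ with initial data $d_{-r^2}(x,\cdot)$. Then $\abs{\nabla\psi}\leq1$ and $\abs{\psi-d_{-r^2}(x,\cdot)}\leq Cr$. Composing $\psi/r$ with a fixed function gives a \emph{cutoff at scale $r$}. This is a function $\chi$ that equals $1$ on $B(x,r)$, is supported in $B(x,C_1r)$, and satisfies $r\abs{\nabla\chi}+r^2\abs{\Box\chi}\leq C$. We fix this constant $C_1\geq2$.

\begin{lemma}[Local estimates]\label{lem.local}
\mbox{}
\begin{itemize}
\item[i)] For each $A$ there is $A'$ such that, if $v$ is caloric on $Q_{A'}$, then for some constant $m\geq0$
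\[
\big\lVert\abs{\nabla v}-m\big\rVert_A+\sup_{Q_A}(\abs{\nabla v}-m)_+\leq C_A\norm{\nabla^2v}_{A'}.
\]
\item[ii)] Let $v$ be caloric on $B(x,Lr)\times[-r^2,t_1]$, where $t_1\leq0$ and $L\geq A$. Suppose $\abs{\nabla v}\leq m$ everywhere and $\abs{\nabla v}\leq b$ at time $-r^2$. Then $\abs{\nabla v}\leq b+C_Ae^{-L}m$ on $B(x,Ar)\times[-r^2,t_1]$.
\item[iii)] If $v$ is caloric with $\abs{\nabla v}\leq m$ on $B(x,C_1r)\times[-r^2,t_1]$, then for all $p\in M$
\[
\int_{-r^2}^{t_1}\int_{B(x,r)}\abs{\nabla^2v}^2d\nu_p\,dt\leq Cm^2e^{-\rho(x,p)/r}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
For ii), compare $\abs{\nabla v}$ with the supersolution $b+m\exp(\psi/r+t/r^2+C-L)$. For iii), integrate
\[
\Box(\chi^2\abs{\nabla v}^2)\leq-\chi^2\abs{\nabla^2v}^2+Cm^2r^{-2}\mathbf 1_{B(x,C_1r)}
\]
against $\nu_p$ and use \eqref{eq.tail}.

For i), let $r=1$ and allow all constants to depend on $A$. We first prove a weak Poincar\'e inequality on a slice with $\abs t$ comparable to $1$. Given $\phi$ and a radius $R_0\geq1$, put
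\[
I(R')=\inf_{\bar\phi\in\RR}\int_{B_t(x,R')}\abs{\phi-\bar\phi}^2,\qquad D=\int_{B_t(x,2R_0)}\abs{\nabla\phi}^2.
\]
Let $h\leq1$ and $R_0\leq R'<R'+h\leq2R_0$. Let $\bar\phi$ be optimal for $I(R'+h)$, and cut off $\phi-\bar\phi$ between the radii $R'+h/2$ and $R'+h$. Apply (K2) to the resulting function and the measures $\nu_{y,t+\sigma^2;t}$, where $y$ runs through a $\sigma$-net of $B_t(x,R')$ and $\sigma\ll h$. The net has at most $C\sigma^{-n}$ points. Chaining along it and using Lemma \ref{lem.basic}\,i), we get
\[
I(R')\leq C\sigma^{-N}\big(D+h^{-2}e^{-ch^2/\sigma^2}I(R'+h)\big),\qquad N=N(n).
\]
If $\sigma$ is a small multiple of $h^2$, this gives $I(R')\leq Ch^{-2N}D+\frac12I(R'+h)$. Iterating with $h_i=\frac12i^{-2}$ yields $I(R_0)\leq CD$. By \eqref{eq.rho}, a weak Poincar\'e inequality also holds on $\rho$-balls.

Let $A_1\gg A$, let $\chi$ be a cutoff at scale $A_1$, and let $A'\gg A_1$. For $t\in[-A_1^2,-A_1^{-2}]$, set
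\[
m(t)^2=\frac{\int\chi\abs{\nabla v}^2d\nu_x}{\int\chi\,d\nu_x},\qquad h(t)=\norm{\nabla^2v}_{L^2(B(x,A'))}.
\]
The Poincar\'e inequality bounds the $L^2$-norm of $\abs{\nabla v}-m(t)$ on $B(x,C_1A_1)$ by $Ch(t)$. Moreover,
\[
(m^2)'\int\chi\,d\nu_x=\int\Big({-2}\chi\abs{\nabla^2v}^2+(\abs{\nabla v}^2-m^2)\Box\chi-2\langle\nabla\chi,\nabla\abs{\nabla v}^2\rangle\Big)d\nu_x,
\]
so $\abs{(m^2)'}\leq C(h^2+mh)$. Hence the oscillation of $m(t)$ is at most $C\norm{\nabla^2v}_{A'}$. This proves the $L^2$-bound on $Q_{A_1}$ with $m=\max m(t)$.

Finally, $\phi=(\abs{\nabla v}-m)_+$ is a subsolution with $\norm\phi_{A_1}+\norm{\nabla\phi}_{A_1}\leq C\norm{\nabla^2v}_{A'}$. Let $\tilde\chi$ be a cutoff at scale $A_1/C_1$, multiplied by a function of time that rises from $0$ to $1$ on $[-9A^2,-4A^2]$. For $(y,t)\in Q_A$,
\[
\phi(y,t)\leq\iint\big(\phi\,\Box\tilde\chi-2\langle\nabla\tilde\chi,\nabla\phi\rangle\big)d\nu_{y,t;s}\,ds.
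\]
By Lemma \ref{lem.basic}\,i) and \eqref{eq.rho}, $H(y,t;\cdot,\cdot)$ is bounded on the support of the integrand. The pointwise bound follows.
\end{proof}

Summing iii) over a net shows that, if $v$ is caloric with $\abs{\nabla v}\leq m$ on $M\times[-r^2,0]$, then
\begin{equation}\label{eq.hesstail}
\int_{-r^2}^0\int_{\{\rho(p,\cdot)\geq Nr\}}\abs{\nabla^2v}^2d\nu_p\,dt\leq Cm^2e^{-N/2}.
\end{equation}

\section{Regions of non-constant entropy}\label{sec.dilation}

We call $p$ \emph{$\eps$-pinched at scale $r$} if $\NN_p(\eps r)-\NN_p(r/\eps)\leq\eps$. In this section we construct approximate dilations about pinched points, and use them to avoid the set where the entropy is smallest.

By (K1), $\WW(r^2)\leq\NN_p(r)\leq\WW(\eps r^2)+C\eps$. Therefore, for $r_1\leq r_2$,
\begin{equation}\label{eq.drop}
\NN_p(\eps r_1)-\NN_p(r_2/\eps)\leq\eps\quad\Longrightarrow\quad\int_{\eps^2r_1^2}^{r_2^2/\eps}\int\tau\abs{E_p}^2d\nu_p\,d\tau\leq C\eps.
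\end{equation}

\begin{lemma}[Approximate dilations]\label{lem.dilation}
For each $\alpha\in(0,1)$ there is $\alpha'\in(0,\alpha)$ with the following property. Suppose $p$ is $\alpha'$-pinched at scale $1$ and $\rho(p,x)\leq1/\alpha$. Then there is a connected set $\Sigma\subset B(p,1/\alpha')$, meeting both $B(x,\alpha)$ and $B(p,\alpha)$, such that $\NN_y(\alpha')\geq\NN_x(\alpha)-\alpha$ for all $y\in\Sigma$.
\end{lemma}

\begin{proof}
We choose first $\sigma\ll\alpha^2$, then a large number $b_0$, and finally $\alpha'$. Write $\tau=e^s$, $\sigma^2=e^{s_0}$ and $\alpha^2=e^{s_1}$. Let $\Phi_s$ be the flow of $\tau\nabla f_p$ with $\Phi_{s_0}=\mathrm{id}$. Then $\nu:=\Phi_s^*\nu_{p;-\tau}$ is independent of $s$.

Put $g_s=\tau^{-1}\Phi_s^*g(-\tau)$ and $F_s=f_p(\Phi_s,-\tau)$. Then $\partial_sg_s=2\Phi_s^*E_p$ and $\partial_sF_s=\tau(\tr E_p)\circ\Phi_s$. By \eqref{eq.drop},
\begin{equation}\label{eq.gdot}
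\int_{s_0-b_0}^{s_1}\int\big(\abs{\partial_sg_s}_{g_s}^2+\abs{\partial_sF_s}^2\big)d\nu\,ds\leq C\alpha'.
\end{equation}
Let $L_s$ be the weighted Laplacian of $(g_s,\nu)$. In this gauge, caloric functions satisfy $-\partial_sv=L_sv$. The densities of conjugate heat kernel measures with respect to $\nu$ satisfy $\partial_s\kappa=L_s\kappa$.

For $b\in[-b_0,0]$ and $y\in M$, let $\kappa_b(y,\cdot,s)$ solve $\partial_s\kappa=L_{s+b}\kappa$ with $\kappa\nu\to\delta_y$ as $s\searrow s_0$. It represents the kernel based at $(y_b,-e^b\sigma^2)$, where $y_b:=\Phi_{s_0+b}(y)$. Given a smooth function $v_1$ with $\abs{v_1}\leq1$, solve $-\partial_sv=L_{s+b}v$ with $v(s_1)=v_1$. Then $\abs{\nabla v}\leq(s_1-s)^{-1/2}$, and Duhamel's formula gives
\[
\partial_b\int v_1\kappa_b(y,\cdot,s_1)\,d\nu=\int_{s_0}^{s_1}\int(\partial_sg)_{s+b}(\nabla v,\nabla\kappa_b)\,d\nu\,ds.
\]
We have $\int\kappa_b(y,\cdot,s)\,d\nu(y)=1$. Moreover, \eqref{eq.hardy} with $\phi=1$ gives
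\[
\iint\abs{\nabla\log\kappa_b}^2\kappa_b\,d\nu\,d\nu\leq C\big(1+(s-s_0)^{-1}\big).
\]
Take the supremum over $v_1$ and integrate in $y$ and $b$. By Cauchy--Schwarz and \eqref{eq.gdot}, the first of the three functions
\[
\sup_b\norm{\kappa_b-\kappa_0}_{L^1(\nu)},\qquad\sup_b\abs{F_{s_0+b}-F_{s_0}}(y),\qquad\int\sup_b\abs{F_{s_1+b}-F_{s_1}}\,\kappa_0\,d\nu
\]
of $y$ has $\nu$-integral $O(\sqrt{\alpha'})$. Here $\kappa_b$ now stands for $\kappa_b(y,\cdot,s_1)$. The same holds for the other two, directly from \eqref{eq.gdot}. Since $\nu(B_{-\sigma^2}(x,\sigma))\geq c_{\alpha,\sigma}$, we can fix $y$ in this ball for which all three are $O(\sqrt{\alpha'})$. Let $\Sigma=\{y_b:-b_0\leq b\leq0\}$.

The second bound and Lemma \ref{lem.basic}\,i) give $f_p(y_b,-e^b\sigma^2)\leq C_{\alpha,\sigma}$. Hence $\rho(p,y_b)\leq C_{\alpha,\sigma}e^{b/2}$, with a constant independent of $b_0$. For $b_0$ large, $\Sigma$ therefore has the required location.

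Up to an additive constant independent of $b$, the potential of the kernel based at $(y_b,-e^b\sigma^2)$, at time $-e^b\alpha^2$, is $F_{s_1+b}-\log\kappa_b$. By the first and third bounds and Markov's inequality, the potentials for $b$ and $0$ differ by $O(\alpha'^{1/4})$ outside a set of measure $O(\alpha'^{1/4})$ for both $\kappa_b\nu$ and $\kappa_0\nu$. By Lemma \ref{lem.basic}\,i), each potential has bounded second moment with respect to its own measure. Thus
\[
\abs{\NN_{y_b,-e^b\sigma^2}(e^{b/2}\alpha)-\NN_{y,-\sigma^2}(\alpha)}=O(\alpha'^{1/8}).
\]
By \eqref{eq.Nlip}, $\NN_{y_b}(e^{b/2}\alpha)\geq\NN_x(\alpha)-C\sigma/\alpha-O(\alpha'^{1/8})$. The claim follows by monotonicity.
\end{proof}

\begin{prop}[Detours through higher entropy]\label{prop.detour}
For $\eps,\eta\in(0,1)$ there is $\gamma>0$ with the following property. Suppose that $\NN_z(r/\gamma)\geq\theta$ for all $z\in B(x,r/\gamma)$, and that $\NN_q(\eps r)\geq\theta+\eps$ for some $q\in B(x,r/\eps)$. Then for each $y\in B(x,r)$ there are connected sets $\Sigma_1,\Sigma_2\subset B(x,r/\gamma)$ such that $\NN_z(\gamma r)\geq\theta+\gamma$ for all $z\in\Sigma_1\cup\Sigma_2$ and
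\[
\rho(x,\Sigma_1),\ \rho(\Sigma_1,\Sigma_2),\ \rho(\Sigma_2,y)\leq\eta r.
\]
\end{prop}

\begin{proof}
Let $r=1$, and let $\Sigma_0\subset B(x,C)$ be a connected set containing $x$ and $y$. In the notation of Lemma \ref{lem.dilation}, set
\[
\alpha_1=\tfrac12\min\{\eps,\eta\},\qquad\alpha_2=\min\{\tfrac12\alpha_1',\tfrac1{C+2}\},\qquad\gamma=\tfrac12\alpha_2'.
\]
There is $x'\in B(x,\alpha_1)$ with $\NN_{x'}(\alpha_1')\geq\theta+\alpha_1'$. Indeed, if $x$ is not $\alpha_1'$-pinched, take $x'=x$. Otherwise, use Lemma \ref{lem.dilation} to dilate $q$ towards $x$. Choose $y'$ near $y$ in the same way.

If no point of $\Sigma_0$ is $\alpha_2'$-pinched, take $\Sigma_1=\Sigma_2=\Sigma_0$. If $p\in\Sigma_0$ is $\alpha_2'$-pinched, use Lemma \ref{lem.dilation} with $\alpha=\alpha_2$ to dilate both $x'$ and $y'$ towards $p$.
\end{proof}

\section{Regions of almost constant entropy}\label{sec.flat}

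We call $(x,r)$ \emph{$\eps$-flat} if every point of $B(x,r/\eps)$ is $\eps$-pinched at scale $r$. In Subsection \ref{subsec.sharp} we construct caloric functions whose Hessians are controlled linearly by the entropy drop. In Subsection \ref{subsec.limit} we identify the coarse geometry at a flat pair. In Subsection \ref{subsec.approx} we approximate general caloric functions by the ones constructed.

\subsection{Caloric Functions with Small Hessian}\label{subsec.sharp}

Let $\bar w_p(t)$ be the mean of $w_p(\cdot,t)$ over $B(p,Ar)$. After rescaling to $r=1$, define
\[
\delta_A(p,r):=\iint_{Q_A(p,r)}\big(\abs{E_p}^2+\abs{w_p-\bar w_p}\big)\,dV\,dt.
\]
It is important that $w_p-\bar w_p$ enters to the first power.

\begin{lemma}[Summability over scales]\label{lem.sum}
Let $r_1\leq r_2$ and $\eps\leq A^{-2}$, and suppose that $\NN_p(\eps r_1)-\NN_p(r_2/\eps)\leq\eps$. Then the sum of $\delta_A(p,r)$ over all $r=2^{-i}r_2\in[r_1,r_2]$ is at most $C_A\eps$.
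\end{lemma}

\begin{proof}
The term $\abs{E_p}^2$ is handled by \eqref{eq.drop}. Let $\tau_0=\eps^2r_1^2$. On $M\times[\tau_0,r_2^2/\eps]$, consider the measure $\mu=\mu_0+\mu_1$, where $\mu_0=\abs{w_p}\nu_{p;-\tau_0}$ is carried by $M\times\{\tau_0\}$ and $d\mu_1=2\sigma\abs{E_p}^2d\nu_{p;-\sigma}\,d\sigma$. By (K1) and Duhamel's formula,
\[
\abs{w_p}\,\nu_{p;-\tau}=\int_{\{\sigma\leq\tau\}}\nu_{z,-\sigma;-\tau}\,d\mu(z,\sigma).
\]
Put $\ell=\rho(p,z)+\sqrt\sigma$, and let $\sqrt\tau\in[r/A,Ar]$.

If $\ell\leq\sqrt\tau/2$, then $\nu_{z,-\sigma;-\tau}$ and $\nu_{p;-\tau}$ differ by at most $C\ell/\sqrt\tau$ in total variation. Indeed, their $W_1$-distance at time $-\ell^2$ is at most $C\ell$, and a caloric function bounded by $1$ at time $-\tau$ is $C/\sqrt\tau$-Lipschitz by then. If $\ell>\sqrt\tau/2$, then \eqref{eq.tail} gives $\nu_{z,-\sigma;-\tau}(B(p,Ar))\leq C_Ar/\ell$. With $m=\mu\{\ell\leq\sqrt\tau/2\}$, we conclude that
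\[
\int_{B(p,Ar)}\abs{w_p+m}\,d\nu_{p;-\tau}\leq C_A\int\min\{\ell/r,r/\ell\}\,d\mu.
\]
The sum of the right-hand sides over $r$ is at most $C_A(\int d\mu_1+r_1^{-1}\int\ell\,d\mu_0)$. The first integral is at most $C\eps$ by \eqref{eq.drop}. For the second, \eqref{eq.hardy} with $\phi=1+d_{-\tau_0}(p,\cdot)/\sqrt{\tau_0}$ gives $\int\ell\,d\mu_0\leq C\sqrt{\tau_0}=C\eps r_1$.
\end{proof}

\begin{lemma}[Caloric replacement]\label{lem.replace}
For each $A$ there is $A'$ with the following property. Let $p,q\in B(x,A)$, and put $h_{pq}=\tau(f_p-f_q)$ and $\delta=\delta_{A'}(p,1)+\delta_{A'}(q,1)$. Then there are a caloric function $U_{pq}$ on $Q_A(x,1)$ and a function $m$ of time alone such that
\[
\norm{\nabla^2U_{pq}}_A^2+\norm{\nabla(U_{pq}-h_{pq})}_A^2+\norm{U_{pq}-h_{pq}-m}_A^2\leq C_A\delta.
\]
\end{lemma}

\begin{proof}
Constants may depend on $A$. We take $A'$ so large that all cutoffs below are supported in $B(p,A')\cap B(q,A')$. Write $h=h_{pq}$ and
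\begin{gather*}
\zeta=(w_q-\bar w_q)-(w_p-\bar w_p),\qquad N=\abs{\nabla f_p}+\abs{\nabla f_q},\\
e=\abs{E_p}^2+\abs{E_q}^2+\abs{w_p-\bar w_p}+\abs{w_q-\bar w_q}.
\end{gather*}
Then $\nabla^2h=\tau(E_p-E_q)$, and by \eqref{eq.w}, $\Box h-\zeta$ depends only on time.

We first bound $\zeta$ in $L^2$. The functions $f_p,f_q,\bar w_p,\bar w_q$ are bounded on our region, and $\tau R\geq-C$. So \eqref{eq.w} gives
\[
N^2\leq C(1+e),\qquad\abs\zeta\leq C\big(1+\sqrt e+N\abs{\nabla h}\big).
\]
In the second inequality the scalar curvature has cancelled. Choose $C'$ so that $\phi=(\abs{\nabla h}-C')_+$ vanishes where $e\leq1$. Then $\phi^2+\abs{\nabla\phi}^2\leq Ce$. Since also $\abs\zeta\leq e$, we have $\zeta^2\leq C(e+N^2\phi^2)$ everywhere. Apply \eqref{eq.hardy} for $p$ and for $q$ to $\chi\phi$, where $\chi$ is a cutoff at scale $A$. This gives
\[
\int_{-A^2}^{-A^{-2}}\int\chi^2\zeta^2\,dV\,dt\leq C\delta.
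\]

Now solve $\Box v=\chi\zeta$ on $M\times[-A^2,-A^{-2}]$ with zero initial data. By \eqref{eq.bochner},
\[
\frac d{dt}\int\abs{\nabla v}^2d\nu_p=-2\int\abs{\nabla^2v}^2d\nu_p-2\int\chi\zeta\,\big(\Lap v-\langle\nabla f_p,\nabla v\rangle\big)d\nu_p.
\]
Using \eqref{eq.hardy} with $\phi=\abs{\nabla v}$, we obtain
\[
\frac d{dt}\int(v^2+\abs{\nabla v}^2)d\nu_p+\int\abs{\nabla^2v}^2d\nu_p\leq C\int(v^2+\abs{\nabla v}^2+\chi^2\zeta^2)d\nu_p.
\]
By Gr\"onwall's inequality, $U_{pq}=h-v+m$ has the required properties for a suitable $m$.
\end{proof}

\subsection{The Coarse Geometry at a Flat Pair}\label{subsec.limit}

Consider $\eps_i$-flat pairs $(x_i,r_i)$ with $\eps_i\to0$, where $t_0$ may depend on $i$, and rescale so that $r_i=1$. All limits are taken along a fixed non-principal ultrafilter. Let $(X,\rho,x)$ be the ultralimit of $(M,\rho,x_i)$. It is a complete metric space.

Call a sequence $v=(v_i)$ \emph{linear} if $v_i$ is caloric on $Q_{A_i}$ with $A_i\to\infty$, $\lim\norm{\nabla v_i}_2<\infty$, and $\norm{\nabla^2v_i}_A\to0$ for every $A$. By Lemma \ref{lem.local}\,i), there is a number $\abs v$ such that, on each $Q_A$, $\abs{\nabla v_i}\to\abs v$ in $L^2$ and $\lim\sup_{Q_A}\abs{\nabla v_i}\leq\abs v$. By polarisation, $\langle\nabla v_i,\nabla v_i'\rangle$ tends in $L^1(Q_A)$ to a constant $\langle v,v'\rangle$. So linear sequences, modulo those with $\abs v=0$, form a Euclidean space $V$. Since any $n+1$ gradients are linearly dependent, $\dim V\leq n$.

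Every class has a representative that is caloric and $(\abs v+o(1))$-Lipschitz on all of $M\times[-A_i^2,0]$, for some $A_i\to\infty$. To see this, fix $A$. Extend $v_i(\cdot,-A^2)$ from a very large geodesic ball to $M$ without increasing its Lipschitz constant, and solve the heat equation. By Lemma \ref{lem.local}\,ii) and iii), the gradient and Hessian of the difference from $v_i$ are as small as we like on $Q_A$. Now let $A=A_i$ tend to infinity slowly.

By \eqref{eq.lip}, the values $v_i(\cdot,0)-v_i(x_i,0)$ of such a representative define a $\abs v$-Lipschitz function on $X$, which we also call $v$. We define $\iota:X\to V$ by $\langle\iota(y),v\rangle=v(y)$.

\begin{prop}[Structure of the limit]\label{prop.limit}
The map $\iota$ is onto, and $c\rho(p,q)\leq\abs{\iota(p)-\iota(q)}\leq\rho(p,q)$. For distinct $p,q\in X$, Lemma \ref{lem.replace} defines an element $U_{pq}\in V$, and
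\begin{equation}\label{eq.mono}
\abs{U_{pq}}\leq C\rho(p,q),\qquad\langle U_{pq},\iota(q)-\iota(p)\rangle\geq c\rho(p,q)^2.
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem.sum}, applying Lemma \ref{lem.replace} with $A\to\infty$ slowly gives a linear sequence $U_{pq}$. Let $\varrho=\rho(p,q)$. By \eqref{eq.hardy}, the mean of $\abs{\nabla h_{pq}}^2$ over $Q_2(p,\varrho)$ is at most $C\varrho^2$. So $\abs{U_{pq}}\leq C\varrho$.

If $y\in B(q,2\sigma)$, $z\in B(p,2\sigma)$ and $\sqrt\tau\in[\sigma,2\sigma]$, then Lemma \ref{lem.basic}\,i) and \eqref{eq.rho} give
\[
h_{pq}(y,-\tau)-h_{pq}(z,-\tau)\geq c\varrho^2-C\sigma^2.
\]
By Lemma \ref{lem.replace} and \eqref{eq.lip}, $U_{pq}(q)-U_{pq}(p)\geq c\varrho^2-C\sigma^2-C\varrho\sigma$. Letting $\sigma\to0$ proves \eqref{eq.mono}, and hence the bi-Lipschitz estimate.

In particular, $\iota(X)$ is closed. If $\iota(X)\neq V$, some open ball in the complement touches $\iota(X)$ at a point $\iota(p)$. Its inner unit normal $v$ satisfies $v(y)-v(p)\leq K\rho(p,y)^2$ on $X$ for some $K$. Given $L$, choose $\sigma$ with $KL^2\sigma\leq1$. By \eqref{eq.lip} and \eqref{eq.tail}, for almost all $i$ the function
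\[
Z_i:=\big(v_i(\cdot,-\sigma^2)-v_i(p_i,0)\big)/\sigma
\]
is at most $C$ outside a set of $\nu_{p_i;-\sigma^2}$-measure $Ce^{-L}$.

On the other hand, for $\xi\in\RR$,
\[
\Box\,e^{\sqrt{-1}\,\xi v_i-\xi^2t}=\xi^2(\abs{\nabla v_i}^2-1)\,e^{\sqrt{-1}\,\xi v_i-\xi^2t}.
\]
The right-hand side is bounded and tends to zero in $d\nu_{p_i}dt$-measure on $[-\sigma^2,0]$. By \eqref{eq.bochner}, the law of $Z_i$ therefore tends to the centred Gaussian of variance $2$. For large $L$ this is a contradiction.
\end{proof}

Fix a small number $\omega>0$. Let $k(x,r)$ be an integer nearest to $\log N/\log(1/\omega)$, where $N$ is the largest cardinality of an $\omega r$-separated subset of $B(x,r)$. If $\omega$ is small in terms of the bi-Lipschitz constant above, then $k(x_i,r_i)=\dim V$ for almost all $i$.

An \emph{$(A,\beta)$-frame} at $(x,r)$ is a $k(x,r)$-dimensional space $\UU$ of caloric functions on $Q_A(x,r)$ on which $\norm{\nabla\,\cdot\,}_2$ is a norm and
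\[
\norm{\nabla^2U}_A\leq\beta\norm{\nabla U}_2\qquad\text{for all }U\in\UU.
\]

\begin{cor}[Existence and maximality of frames]\label{cor.frames}
There are $A_*\geq2$ and $c_*\in(0,1)$ such that for each $A\geq A_*$ there are $A'$ and $\eps_A$ with the following properties. Let $(x,r)$ be $\eps_A$-flat and $k=k(x,r)$.
\begin{itemize}
\item[i)] We have $k(y,\sigma)=k$ if $y\in B(x,Ar)$ and $\sigma\in[r/A,Ar]$.
\item[ii)] There is no $(k+1)$-dimensional space of caloric functions on $Q_{A_*}$ on which $\norm{\nabla\,\cdot\,}_2$ is a norm and $\norm{\nabla^2v}_{A_*}\leq A_*^{-1}\norm{\nabla v}_2$.
\item[iii)] Suppose every point of $B(x,r)$ is within $c_*r$ of a point $z$ with $\delta_{A'}(z,r)\leq\delta$. Then there is an $(A,C_A\sqrt\delta)$-frame at $(x,r)$.
\end{itemize}
\end{cor}

\begin{proof}
Parts i) and ii) follow from Proposition \ref{prop.limit} by contradiction. For ii), a sequence of counterexamples with $A_*\to\infty$ would give $k+1$ orthogonal nonzero elements of $V$.

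For iii), Lemma \ref{lem.sum} allows us to assume that $\delta$ is as small as we like. Let $Z$ be the set of points $z\in B(x,2r)$ as in the hypothesis. By Lemma \ref{lem.replace}, it suffices to find $k$ pairs $(p_l,q_l)$ in $Z$ with $\norm{\sum_l\xi_l\nabla h_{p_lq_l}}_2\geq c\abs\xi$ for all $\xi\in\RR^k$. Arguing by contradiction, it is enough to do this in the limit.

Given a unit vector $e\in V$, there are limits $p,q$ of points of $Z$ with $\abs{\iota(q)-\iota(p)-ce}\leq2c_*$. If $c_*$ is small, \eqref{eq.mono} gives $\langle U_{pq},e\rangle\geq c'>0$ and $\abs{U_{pq}}\leq C$. Choosing $e$ successively orthogonal to the vectors already found, we obtain a basis of $V$ whose Gram matrix is uniformly positive.
\end{proof}

By Lemma \ref{lem.sum}, part iii) always gives an $(A,C_A\sqrt\eps)$-frame at an $\eps$-flat pair with $\eps\leq\eps_A$. We also record a consequence of Lemma \ref{lem.local}\,i). Given $L$, let $A$ be large and $\beta$ small. Then an $(A,\beta)$-frame at an $\eps_A$-flat pair $(x,r)$ is an $(L,C_L\beta)$-frame at each $(y,\sigma)$ with $y\in B(x,Lr)$ and $\sigma\in[r/L,Lr]$. Its elements satisfy
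\begin{equation}\label{eq.framesup}
\sup_{Q_L(x,r)}\abs{\nabla U}\leq2\sup_{Q_2(y,\sigma)}\abs{\nabla U}.
\end{equation}

\subsection{Approximation by Frames}\label{subsec.approx}

\begin{lemma}[Projection onto a frame]\label{lem.project}
For each $L$ there are $A$ and $\eps$ with the following property. Let $\UU$ be an $(A,\beta)$-frame at an $\eps$-flat pair, with $\beta\leq\eps$. For every caloric function $v$ on $Q_A$ there is $U\in\UU$ with
\[
\sup_{Q_L}\abs{\nabla(v-U)}\leq C_L\big(\norm{\nabla^2v}_A+\beta\norm{\nabla v}_2\big).
\]
\end{lemma}

\begin{proof}
Let $U$ minimise $\norm{\nabla(v-U)}_2$ and put $v'=v-U$. Then $\norm{\nabla^2v'}_A\leq\norm{\nabla^2v}_A+\beta\norm{\nabla v}_2$. We must have $\norm{\nabla v'}_2\leq2A_*\norm{\nabla^2v'}_{A_*}$, since otherwise $\UU\oplus\RR v'$ would contradict Corollary \ref{cor.frames}\,ii). Now apply Lemma \ref{lem.local}\,i) to $v'$.
\end{proof}

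\begin{lemma}[Improved approximation at a smaller scale]\label{lem.improve}
Let $L\geq2$ and $\vartheta\in(0,1)$. For every sufficiently small $\lambda$ there are $A$ and $\eps$ with the following property. Let $\UU$ be an $(A,\eps)$-frame at an $\eps$-flat pair $(x,r)$, and let $v$ be caloric with $\abs{\nabla v}\leq1$ on $B(x,C_1r)\times[-r^2,-\lambda^2r^2]$. Then there is $U\in\UU$ with
\[
\abs{\nabla(v-U)}\leq\vartheta\qquad\text{on }B(x,L\lambda r)\times[-L^2\lambda^2r^2,-\lambda^2r^2].
\]
\end{lemma}

\begin{proof}
Let $r=1$. Choose $L_1$ large depending on $\vartheta$, and let $A_1\geq L_1$ be given by Lemma \ref{lem.project} for $L_1$. Consider the cylinders $Q_{A_1}(x,\sigma)$ with $\sigma=A_1^{-2i-1}\geq(A_1+L)\lambda$, $i\geq0$. They have disjoint interiors and lie in $B(x,1)\times[-1,-\lambda^2]$. Their number $N$ tends to infinity as $\lambda\to0$. By Lemma \ref{lem.local}\,iii), one of them satisfies $\norm{\nabla^2v}_{A_1}^2\leq C_{A_1}/N$.

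If $\lambda$ and then $\eps$ are small, Lemma \ref{lem.project} at $(x,\sigma)$ gives $U\in\UU$ with $\abs{\nabla(v-U)}\leq\vartheta/2$ on $Q_{L_1}(x,\sigma)$. By \eqref{eq.framesup}, $\abs{\nabla U}\leq4$ on $Q_{1/\lambda}(x,1)$. Lemma \ref{lem.local}\,ii) now gives $\abs{\nabla(v-U)}\leq\vartheta/2+Ce^{-L_1}\leq\vartheta$ on $B(x,\sigma)\times[-\sigma^2,-\lambda^2]$.
\end{proof}

For a caloric map $u=(u_1,\dots,u_k)$, write $u(y)=u(y,0)$ and
\[
G(x,r):=\Big(\int\langle\nabla u_l,\nabla u_m\rangle\,d\nu_{x;-r^2}\Big)_{l,m}.
\]
By \eqref{eq.bochner}, $G$ is non-decreasing in $r$ as a quadratic form, and
\begin{equation}\label{eq.D}
D(x,r):=\tr\big(G(x,1)-G(x,r)\big)=2\int_{-1}^{-r^2}\int\abs{\nabla^2u}^2d\nu_x\,dt.
\end{equation}
From now on, $\Psi$ denotes any positive quantity that tends to zero with $\eps$ when parameters such as $L$, $\lambda$ and $A$ are fixed, uniformly in $t_0$ and in the points and scales involved.

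\begin{prop}[Caloric coordinates]\label{prop.chart}
Fix $L\geq2$. Let $(o,1)$ be $\eps$-flat, with $\eps$ small, and let $k=k(o,1)$. There is a caloric map $u:M\times[-1/\Psi,0]\to\RR^k$ with $\abs{\nabla u_l}\leq2$ and $G(\cdot,1)\geq\frac34I$ on $B(o,L)$.

Moreover, suppose that $(x,r)$ is $\eps$-flat, $r\leq1$, $k(x,r)=k$ and $G(x,r)\geq\frac12I$. Then the following hold, with $C_2$ independent of $L$.
\begin{itemize}
\item[i)] $\rho(y,z)\leq C_2\abs{u(y)-u(z)}+\Psi r$ for all $y,z\in B(x,Lr)$.
\item[ii)] If $\abs{\xi-u(x)}\leq Lr$, there is $y$ with $\abs{u(y)-\xi}\leq\Psi r$ and $\rho(x,y)\leq C_2\abs{\xi-u(x)}+r$.
\item[iii)] $\int_{-L^2r^2}^{-r^2/L^2}\int\abs{\nabla^2u}^2d\nu_p\,dt\leq\Psi$ for all $p\in B(x,Lr)$.
\end{itemize}
\end{prop}

\begin{proof}
We argue by contradiction along a sequence with $\eps\to0$. For existence, take global representatives of an orthonormal basis of $V$. The mean of $G(\cdot,\sigma)$ over $\sigma\in[\frac12,1]$ tends to $I$ on $B(o,L)$, so monotonicity gives the bound on $G(\cdot,1)$.

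For i)--iii), take the limit based at $(x,r)$. Given $A$ and $\vartheta$, apply Lemma \ref{lem.improve} at a sufficiently large fixed scale. It shows that $u_l$ is $\vartheta$-close in gradient to an element of a frame on $Q_{C_1A}(x,r)$. By Lemma \ref{lem.local}\,iii), $\lim\norm{\nabla^2u_l}_A\leq C_A\vartheta$. Since $\vartheta$ is arbitrary, each $u_l$ is linear. Together with \eqref{eq.hesstail}, this proves iii).

By the monotonicity of $G$, the Gram matrix of $u_1,\dots,u_k\in V$ is at least $\frac12I$. Since $\dim V=k$, parts i) and ii) follow from Proposition \ref{prop.limit}.
\end{proof}

\section{Construction of short curves}\label{sec.proof}

We prove Theorem \ref{thm.rho} by induction on the entropy. Let $\Lambda$ be a large constant, which will be chosen last. We say that $(x,r)$ has \emph{level $\theta$} if $\Lambda r\leq\sqrt{t_0}$ and $\NN_y(\Lambda r)\geq\theta$ for all $y\in B(x,\Lambda r)$. Define
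\[
\Gamma(\theta):=\sup\big\{d_0(x,y)/r\ :\ (x,r)\text{ has level }\theta,\ y\in B(x,r)\big\},
\]
with $\sup\emptyset=0$. This is finite because $d_0\leq C_{t_0}\rho$, and it vanishes for $\theta>0$.

\begin{prop}[The inductive step]\label{prop.step}
There are constants $\Lambda$, $\gamma>0$ and $C$, independent of $t_0$ and $\theta$, such that $\Gamma(\theta)\leq C\big(1+\Gamma(\theta+\gamma/2)\big)$.
\end{prop}

The proof occupies the next three subsections. Fix a pair of level $\theta$, rescale it to $(o,1)$, and let $x\in B(o,1)$. We have to estimate $d_0(o,x)$. Every pair $(y,r)$ with $y\in B(o,\Lambda/2)$ and $r\leq\frac12$ also has level $\theta$, so
\begin{equation}\label{eq.inherit}
d_0(y,z)\leq\Gamma(\theta)\rho(y,z)\qquad\text{if }y\in B(o,\Lambda/2)\text{ and }\rho(y,z)\leq\tfrac12.
\end{equation}

Call $(y,r)$ \emph{low} if $\NN_z(\eps r)\leq\theta+\eps$ for all $z\in B(y,r/\eps)$. If $y\in B(o,C)$, $r\leq1$ and $\Lambda$ is large, then low pairs are $\eps$-flat. Let $r_*$ be the rescaled value of $\sqrt{T-t_0}$. We first assume that $(o,1)$ is low, that $r_*<1$, and that $k=k(o,1)\geq1$. Let $u$ be given by Proposition \ref{prop.chart}, with its parameter chosen as large as needed below.

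\subsection{A Stopping Time Construction}

Let $\lambda$ be a small negative power of $2$, and put $r_j=\lambda^j$ and $I_j=[-r_j^2,-r_{j+1}^2]$. Subdivide $\Omega=u(o)+[-4n,4n]^k$ into closed cubes of side $8nr_j$. These are the cubes of generation $j$. For such a cube $P$, we write $r_P=r_j$ and denote its Lebesgue measure by $\abs P$.

We inductively assign to some cubes $P$ a point $x_P$ such that $u(x_P)$ is within $r_P$ of the centre of $P$, starting with $x_\Omega=o$. A cube with an assigned point is \emph{final} if one of the following holds, and \emph{active} otherwise:
\[
\text{(a) }(x_P,r_P)\text{ is not low},\qquad\text{(b) }D(x_P,r_P)>\tfrac14,\qquad\text{(c) }r_P\leq r_*.
\]
If $P$ is active, then $k(x_P,r_P)=k$ by Corollary \ref{cor.frames}\,i) and induction, and $G(x_P,r_P)\geq\frac12I$ by \eqref{eq.D}. So Proposition \ref{prop.chart}\,ii) allows us to assign to each child $P'$ a point $x_{P'}\in B(x_P,Cr_P)$.

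By (c), the construction terminates, and the final cubes partition $\Omega$. All assigned points lie in $B(o,L_0-2)$ for a constant $L_0$ independent of $\lambda$. By \eqref{eq.lip}, $u$ is $2n$-Lipschitz on $B(o,L_0)$. In particular, $u(B(x_P,r_P))\subset P$.

Let $3P$ denote the concentric cube of triple side. There is $C_3\geq2$, independent of $\lambda$, such that for every active or final cube $P$
\begin{equation}\label{eq.inj}
y\in B(o,L_0),\ u(y)\in3P\quad\Longrightarrow\quad\rho(y,x_P)\leq C_3r_P.
\end{equation}
For $P=\Omega$, this is Proposition \ref{prop.chart}\,i). If it holds for the parent $\hat P$ of $P$, then $y$ and $x_P$ both lie in $B(x_{\hat P},C_3r_{\hat P})$. Proposition \ref{prop.chart}\,i) at $\hat P$, with $\Psi\leq\lambda$, then gives $\rho(y,x_P)\leq(24n^2C_2+1)r_P$. So $C_3=24n^2C_2+2$ works.

Let $\Omega_j$ be the union of the active cubes of generation $j$. For such a cube $P$, set
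\[
N_P:=\dist\big(u(x_P),\RR^k\setminus\Omega_j\big)/(2nr_j).
\]
By \eqref{eq.inj},
\begin{equation}\label{eq.cover}
\{\rho(x_P,\cdot)<N_Pr_j\}\subset\bigcup_{P'\subset\Omega_j}B(x_{P'},C_3r_j),
\end{equation}
where $P'$ runs through the active cubes of generation $j$.

If $N_P\leq N$, with $N\geq1$, then $P$ is within $CNr_j$ of $\partial\Omega$ or of a final cube $F$ with $r_F\geq r_j$. For given $F$ and $j$, these cubes lie outside $F$ and so have total measure at most $CN^kr_jr_F^{k-1}$. The same applies to $\partial\Omega$. Summing over $j$ and $F$, we find
\begin{equation}\label{eq.boundary}
\sum_{P\text{ active},\ N_P\leq N}\abs P\leq CN^k.
\end{equation}

\subsection{The Coordinates Rarely Degenerate}

\begin{lemma}[Measure of the degenerate cubes]\label{lem.carleson}
For a suitable constant $\lambda$, the final cubes satisfying \textup{(b)} have total measure at most $\Psi$.
\end{lemma}

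\begin{proof}
We will choose first a large $L$, then a small $\lambda$, and then a large $A$. Sums over $P$ or $P'$ run over active cubes, and sums over $F$ over final cubes.

\emph{Step 1: choice of frames.} Let $P$ be active, and let $A'$ be as in Corollary \ref{cor.frames}. In each child of $P$, choose a final cube $F$ minimising $\delta_{A'}(x_F,r_P)$. By \eqref{eq.inj}, every point of $B(x_P,r_P)$ is within $2C_3\lambda r_P\leq c_*r_P$ of one of the chosen points $x_F$. So there is an $(A,\beta_P)$-frame $\UU_P$ at $(x_P,r_P)$ with
\[
\abs P\beta_P^2\leq C_{\lambda,A}\sum_{F\subset P}\abs F\,\delta_{A'}(x_F,r_P).
\]
The parent $\hat F$ of a final cube is active, so $\NN_{x_F}(\eps r_{\hat F})-\NN_{x_F}(1/\eps)\leq\eps$. Lemma \ref{lem.sum} therefore gives
\begin{equation}\label{eq.betasum}
\sup_P\beta_P\leq\Psi,\qquad\sum_P\abs P\beta_P^2\leq\Psi.
\end{equation}

\emph{Step 2: a recursion.} Let $v$ be a component of $u$, and put $C_4=C_1C_3$. For an active cube $P$ of generation $j$, define
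\[
W_P=B(x_P,C_4r_j)\times[-C_4^2r_j^2,-r_{j+1}^2],\qquad b_P=\min_{U\in\UU_P}\,\sup_{W_P}\abs{\nabla(v-U)},
\]
and let $U_P$ be a minimiser. By Proposition \ref{prop.chart}\,iii) and Lemma \ref{lem.project}, $b_P\leq\Psi$.

Suppose that $j\geq1$ and $N_P>L$. By \eqref{eq.cover}, $B(x_P,Lr_j)$ is covered by those balls $B(x_{P'},C_3r_j)$ that meet it. We call the corresponding cubes $P'$ \emph{neighbours} of $P$. They include $P$ and lie within $CLr_j$ of it. We claim that
\begin{equation}\label{eq.recursion}
b_P\leq\tfrac15b_{\hat P}+Ce^{-L}\max_{P'}b_{P'}+C_{L,\lambda}\,\beta,\qquad\beta:=\beta_{\hat P}+\max_{P'}\beta_{P'},
\end{equation}
where the maxima are over neighbours and $C$ is independent of $L$ and $\lambda$.

Since $B(x_P,C_1r_{j-1})\subset B(x_{\hat P},C_4r_{j-1})$, we can apply Lemma \ref{lem.improve} to $v-U_{\hat P}$ at $(x_P,r_{j-1})$. For small $\lambda$, it gives $U\in\UU_{\hat P}$ with
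\begin{equation}\label{eq.initial}
\abs{\nabla(v-U)}\leq\tfrac1{10}b_{\hat P}\qquad\text{on }B(x_P,2Lr_j)\times[-4L^2r_j^2,-r_j^2].
\end{equation}
By \eqref{eq.framesup}, $U$ and all $U_{P'}$ have bounded gradient on the regions considered.

For a neighbour $P'$, we have $\abs{\nabla(U-U_{P'})}\leq b_{P'}+b_{\hat P}$ on $B(x_{P'},2r_j)\times[-4r_j^2,-r_j^2]$. The Hessian of $U-U_{P'}$ has norm at most $C_{L,\lambda}\beta$ on a cylinder that is as large as we need, provided $A$ is large. By Lemma \ref{lem.local}\,i), the gradient bound extends to all of $W_{P'}$ up to an error $C_{L,\lambda}\beta$. Consequently,
\[
\abs{\nabla(v-U)}\leq m:=2\max_{P'}b_{P'}+b_{\hat P}+C_{L,\lambda}\beta\qquad\text{on }B(x_P,Lr_j)\times I_j.
\]
By \eqref{eq.initial} and Lemma \ref{lem.local}\,ii), $\abs{\nabla(v-U)}\leq\frac1{10}b_{\hat P}+Ce^{-L}m$ on $W_P$. Finally, Lemma \ref{lem.project} allows us to replace $U$ by an element of $\UU_P$, with an error $C_{L,\lambda}\beta$ on $W_P$. This proves \eqref{eq.recursion}.

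Square \eqref{eq.recursion}, multiply by $\abs P$, and sum. For $P=\Omega$ and for cubes with $N_P\leq L$, use instead $b_P\leq\Psi$ and \eqref{eq.boundary}. With \eqref{eq.betasum}, we get
\[
\sum_P\abs Pb_P^2\leq\big(\tfrac3{25}+CL^ke^{-2L}\big)\sum_P\abs Pb_P^2+\Psi.
\]
Fix $L$ so that the factor in brackets is at most $\frac12$, and then fix $\lambda$ and $A$. Constants may now depend on these choices. We conclude that
\begin{equation}\label{eq.bsum}
\sum_P\abs Pb_P^2\leq\Psi.
\end{equation}

\emph{Step 3: the Hessian of $v$.} Let $F$ be final, and let $P\supset F$ be active of generation $j$. Then $\rho(x_F,x_P)\leq C_3r_j$. On each ball $B(x_{P'},C_3r_j)$ in \eqref{eq.cover}, write $v=(v-U_{P'})+U_{P'}$. Estimate the first summand by Lemma \ref{lem.local}\,iii), and the second by the definition of a frame and Lemma \ref{lem.basic}\,i).

The rest of $M$ contributes at most $Ce^{-N_P/2}$ by \eqref{eq.cover} and \eqref{eq.hesstail}. It also contributes at most $\Psi$ by Proposition \ref{prop.chart}\,iii). Taking the geometric mean of these two bounds, we obtain
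\[
\int_{I_j}\int\abs{\nabla^2v}^2d\nu_{x_F}\,dt\leq C\sum_{P'\text{ of generation }j}e^{-c\dist(P,P')/r_j}\big(b_{P'}^2+\beta_{P'}^2\big)+\Psi e^{-N_P/4}.
\]
Multiply by $\abs F$ and sum over $j$, over $F$, and over the components of $u$. By \eqref{eq.D}, \eqref{eq.boundary}, \eqref{eq.betasum} and \eqref{eq.bsum},
\[
\sum_F\abs F\,D(x_F,r_F)\leq\Psi.
\]
The lemma follows from Markov's inequality.
\end{proof}

\subsection{Choosing a Segment}

\begin{proof}[Proof of Proposition \ref{prop.step}]
Let $\eta>0$ be small. Translate the segment from $u(o)$ to $u(x)$ by a vector chosen uniformly at random in the ball of radius $\eta$. It meets a given final cube $F$ with probability at most $C\eta^{-k}r_F^{k-1}$. By Lemma \ref{lem.carleson}, there is a translate for which the set $\mathcal F$ of final cubes meeting it satisfies
\begin{equation}\label{eq.segment}
\sum_{F\in\mathcal F}r_F\leq C\eta^{-n},\qquad\sum_{F\in\mathcal F\text{ satisfying (b)}}r_F\leq\Psi\eta^{-n}.
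\end{equation}

The endpoints of the translate are joined by a chain of distinct cubes in $\mathcal F$, in which consecutive cubes touch. If $F$ and $F'$ touch and $r_{F'}\leq r_F$, then $F'\subset3F$, so $\rho(x_F,x_{F'})\leq C_3r_F$ by \eqref{eq.inj}.

Let $F$ be the last cube of the chain. Apply \eqref{eq.inj} to the smallest cube $P\supset F$ with $r_P\geq\eta$. This gives $\rho(x,x_F)\leq2C_3\max\{r_F,\eta/\lambda\}$. The same holds for $o$ and the first cube. With \eqref{eq.inherit}, we obtain
\begin{equation}\label{eq.chain}
d_0(o,x)\leq C\eta\,\Gamma(\theta)+2\sum_{F\in\mathcal F}\ell_F,\qquad\ell_F:=\sup_{y\in B(x_F,2C_3r_F)}d_0(x_F,y).
\end{equation}

We estimate $\ell_F$ in each case. In case (c), $\ell_F\leq Cr_F$ by \eqref{eq.rho} and Lemma \ref{lem.basic}\,iv). In case (b), we have $r_F\leq\Psi$, so $\ell_F\leq Cr_F\Gamma(\theta)$ by \eqref{eq.inherit}.

In case (a), apply Proposition \ref{prop.detour} at scale $r=2C_3r_F$, with the parameters $\eps/(2C_3)$ and $\eta^{n+1}$. This determines $\gamma$, and we take $\Lambda\gg1/\gamma+1/\eps$. The three gaps are estimated by \eqref{eq.inherit}. By \eqref{eq.Nlip}, the pairs $(z,c\gamma^2r/\Lambda)$ with $z\in\Sigma_1\cup\Sigma_2$ have level $\theta+\gamma/2$. Each $\Sigma_i$ is connected and, by the doubling property, is covered by $C_{\gamma,\Lambda}$ of the corresponding balls. Hence
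\[
\ell_F\leq C\eta^{n+1}r_F\Gamma(\theta)+C_{\gamma,\Lambda}\,r_F\Gamma(\theta+\gamma/2).
\]

Inserting these bounds and \eqref{eq.segment} into \eqref{eq.chain} gives
\begin{equation}\label{eq.final}
d_0(o,x)\leq\big(C\eta+\Psi\eta^{-n}\big)\Gamma(\theta)+C_{\eta,\gamma,\Lambda}\big(1+\Gamma(\theta+\gamma/2)\big).
\end{equation}

This also holds in the three cases we excluded. If $(o,1)$ is not low, argue as in case (a). If $r_*\geq1$, argue as in case (c). If $(o,1)$ is low and $k=0$, then $\rho(o,x)\leq\Psi$ by Proposition \ref{prop.limit}, and \eqref{eq.inherit} applies.

Now choose $\eta$, and then $\eps$, so that the coefficient of $\Gamma(\theta)$ in \eqref{eq.final} is at most $\frac12$. This fixes $\gamma$ and $\Lambda$. Take the supremum over all pairs of level $\theta$ and all $x$. Since $\Gamma(\theta)$ is finite, the first term can be absorbed.
\end{proof}

\subsection{Proofs of Theorem \ref{thm.main} and Corollary \ref{cor.main}}

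\begin{proof}[Proof of Theorem \ref{thm.rho}]
By (K1), there is a constant $Y$ such that every pair with $\Lambda r\leq\sqrt{t_0}$ has level $-Y$. Applying Proposition \ref{prop.step} at most $2Y/\gamma+1$ times gives $\Gamma(-Y)\leq C$. So $d_0\leq C\rho$ whenever $\rho\leq\sqrt{t_0}/\Lambda$. The space $(M,\rho)$ is connected and doubling, and has diameter at most $C$. Hence $d_0\leq C$, which settles the remaining pairs of points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
We return to the original time variable. The first inequality in \eqref{eq.distortion} is Lemma \ref{lem.basic}\,ii). For $t\leq T/2$, the second is Lemma \ref{lem.basic}\,iv). For $t\geq T/2$, it follows from Theorem \ref{thm.rho} with $t_0=t$ and from \eqref{eq.rho}. Substituting \eqref{eq.distortion} into Lemma \ref{lem.basic}\,i) gives \eqref{eq.gauss}. Conversely, \eqref{eq.gauss} with $x=y$ gives \eqref{eq.L}.
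\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.main}]
Perelman \cite[Corollary 9.5]{P} bounds $H$ from below in terms of the reduced distance. Testing the reduced distance with a constant path, we get
\[
H(x,t;x,s)\geq\frac1{(4\pi(t-s))^{n/2}}\exp\Big({-\frac1{2\sqrt{t-s}}}\int_s^t\sqrt{t-t'}\,R(x,t')\,dt'\Big).
\]
If $R(\cdot,t')\leq C_0/(T-t')\leq C_0/(t-t')$, this gives \eqref{eq.L} with $a=(4\pi)^{-n/2}e^{-C_0}$. Part i) now follows from Theorem \ref{thm.main}, taking $s=0$ for the diameter bound.

The first inequality in \eqref{eq.distortion} gives $\limsup_{s\nearrow T}d_s\leq\liminf_{t\nearrow T}d_t$, so $d_t$ converges pointwise. The second gives $d_t\leq C(d_s+\sqrt{T-s})$ for all $t\geq s$, so the family $(d_t)$ is equicontinuous on $M\times M$. The convergence is therefore uniform, which proves ii).

Uniform convergence implies Gromov--Hausdorff convergence to $M/\{d_T=0\}$. This space is compact as a continuous image of $M$, and it is geodesic as a limit of compact geodesic spaces.
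\end{proof}

\end{document}
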